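# Completing low-rank matrices without incoherence

Claude

*Autonomous unpublished manuscript*

## Abstract

Matrix completion asks for a low-rank matrix given a random subset of its entries. The known efficient guarantees for uniform sampling need well-spread singular vectors, although uniqueness of the completion does not.

We remove this assumption. Suppose a rational matrix with $N$ rows and columns in total is determined, with probability $1/2$, by its rank and by entries sampled at rate $p_0$. We give one polynomial-time algorithm that recovers every such matrix exactly at rate $O(p_0\log^3N)$. In particular, $O(nr\log^3 n)$ entries suffice for every $n\times n$ matrix of rank $r$ in general position, whatever its coherence and condition number. At an arbitrary rate $p$, every rank-$r$ matrix is recovered outside $O(r\log^2N/p)$ rows and columns.

The proof builds on the role of flat marginals in the theory of the diamond norm. We create such marginals by reweighting the error of the algorithm.

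## 1 Introduction

Filling in a low-rank matrix from uniformly random entries is a basic problem in collaborative filtering, sensor localization and statistics. Its theory is organized around *incoherence*. If all leverage scores of an $n\times n$ matrix of rank $r$ are at most $\mu r/n$, then nuclear norm minimization recovers it from about $\mu rn$ entries, up to logarithms. This line of work began with [1, 2, 3] and has recently reached $O(\mu rn\log n)$ [4, 5], which is optimal for the worst matrix with given $\mu$ and $r$.

For an individual matrix, however, $\mu$ can be a poor guide. Rescaling rows changes it at will and has no effect on whether the samples determine the matrix. Algebraic methods give conditions for unique completion of generic matrices regardless of coherence [6, 7], but no efficient algorithm at those sampling rates. This leaves a basic question: *can a matrix be completed efficiently whenever uniformly random samples determine it?*

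There are several partial answers. Coherent matrices can be completed if the sampling distribution is adapted to their leverage scores [8]. For uniform sampling, Wang, Zhang and Zhang [9] propose to learn row and column weights, but their estimates need a number of samples that grows with the condition number. The closest work is that of Kelner, Li, Liu, Sidford and Tian [10], who ask what is possible under a rank bound alone, and what can replace incoherence. They complete 99% of the rows and columns of any matrix from $\tilde O(n^{1+o(1)}r)$ samples, with a hidden dependence on the accuracy. For full completion they need the row and column spaces to keep a distance from all sparse vectors.

In this work, we answer the question affirmatively, up to a factor $\log^3 n$ in the sampling rate. The rate is governed by a combinatorial quantity, the *strength* of the matrix. The size of the entries affects only the running time.

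Our starting point is the study of the diamond norm by Kliesch, Kueng, Eisert and Gross [11]. They replace the nuclear norm by its supremum over local reweightings, and show that the two agree exactly when the partial traces of $\sqrt{XX^*}$ and $\sqrt{X^*X}$ are flat. There, flatness is a hypothesis on the signal. We instead *enforce* it, by optimizing over weights, and we apply it to the error. On matrices with flat marginals, entrywise sampling is uniformly close to an isometry. This lets an algorithm adapt its weights to the samples arbitrarily often.

We borrow several other ideas. Equalizing leverage scores by rescaling goes back to Forster [12]; see [13] for its use in removing bit complexity from sample bounds, and [14] for reweighting few rows. Our iteration combines the log-det penalty [15] with soft thresholding [16]. The sampling bound is related to optimistic rates for smooth losses [17], and it concerns a class modeled on the decomposable matrices of [18].

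## 2 Preliminaries

### 2.1 Matrices and marginals

Matrices are real and of size $n_1\times n_2$, and $N=n_1+n_2$. A *line* is a row or a column. We write $A_{S,T}$ for a submatrix, $D_x$ for the diagonal matrix with diagonal $x$, and $yz$ for the entrywise product of vectors. The spectral, Frobenius and nuclear norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$. By Mirsky's theorem, the nuclear distance from $A$ to the matrices of rank at most $k$ is the sum of all but the $k$ largest singular values.

For an orthogonal projector $\Pi$ we set $\Pi^\perp=\mathbb 1-\Pi$. The numbers $\Pi_{jj}$ are the *leverage scores* of its range.

Let $A=U\Sigma V^T$ be a compact singular value decomposition. The *marginal* of row $i$ is $(U\Sigma U^T)_{ii}$, and that of column $j$ is $(V\Sigma V^T)_{jj}$. Each of the two families sums to $\|A\|_*$. They are the squared row norms of the factors in
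$$A=(U\Sigma^{1/2})(V\Sigma^{1/2})^T. \tag{1}$$
For diagonal weights, the analogue of the diamond norm is the max-norm $\max\|D_xAD_y\|_*$, taken over unit vectors $x,y$ [19]. The marginals are the analogues of the partial traces in [11]. By (1), the largest marginal bounds the max-norm.

### 2.2 Completion from random entries

A *sample of rate $p$* is a set $\Omega$ that contains each position independently with probability $p$. The map $P_\Omega$ sets all other entries to zero. We put $\langle A,B\rangle_\Omega=\langle P_\Omega A,B\rangle/p$ and $\|A\|_\Omega^2=\langle A,A\rangle_\Omega$.

A matrix is *$\beta$-bit* if its entries are ratios of integers of modulus at most $2^\beta$. Algorithms receive $\beta$, a rational $p$, the set $\Omega$ and the observed entries. "Polynomial time" means polynomial in $N$, $\beta$ and the length of the input. The rank need not be known.

**Definition 1 (Strength).** For $M$ of rank $r\ge1$, let $\operatorname{str}(M)$ be the largest $\chi$ such that
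$$\operatorname{rank}M_{S,T}\ge r-\frac{|S^c|+|T^c|}{\chi}\qquad\text{for all }S,T. \tag{2}$$

This is the smaller of the strengths of the row and column matroids, a notion familiar from matroid sampling [20]. Clearly $\operatorname{str}(M)\le N$.

**Proposition 2 (Necessary rate).** The probability that $M$ is the only matrix of rank at most $r$ with its observed entries is at most $(p\operatorname{str}(M))^{\min(n_1,n_2)}$.

*Proof.* By Sylvester's inequality, the rank lost by deleting rows and columns is at most the sum of the two separate losses. So the strength is attained by deleting lines of one kind, say a set $I$ of rows whose removal lowers the rank by $d=|I|/\operatorname{str}(M)\geq 1$. The column space then contains a $d$-dimensional subspace supported on $I$.

If some column has fewer than $d$ observed entries in $I$, a nonzero vector of this subspace vanishes on them. Adding it to that column gives another completion of rank at most $r$. By Markov's inequality, each column avoids this with probability at most $p|I|/d$, and the columns are independent. ∎

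## 3 Results

Our main result shows that the rate $1/\operatorname{str}(M)$ is essentially sufficient as well.

**Theorem 3 (Exact completion).** There are an absolute constant $C$ and a randomized polynomial-time algorithm with the following property. If $M\neq0$ is a $\beta$-bit matrix and
$$p\ge \frac{C\log^3N}{\operatorname{str}(M)},$$
then the algorithm returns $M$ with probability at least $1-N^{-9}$.

Together with Proposition 2, this gives the following.

**Corollary 4 (Uniqueness implies efficient recovery).** Suppose that, with probability at least $1/2$, a sample of rate $p_0$ determines $M$ among the matrices of rank at most $\operatorname{rank}M$. Then the conclusion of Theorem 3 holds at every rate $p\ge2Cp_0\log^3N$.

Our second result needs no assumption on the matrix or on the rate.

**Theorem 5 (Partial completion).** There are an absolute constant $C$ and a deterministic polynomial-time algorithm for which the following holds with probability at least $1-N^{-10}$ over $\Omega$. For all $\beta$ and all nonzero $\beta$-bit matrices $M$ simultaneously, the output equals $M$ outside at most $C\operatorname{rank}(M)\log^2N/p$ lines.

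The algorithm need not identify the exceptional lines. We outline the argument here and give the full proofs in Section 5.

*Proof idea.* We fit the samples with a logarithmic penalty on the singular values. A line that carries too much of the objective has its weight halved. When neither fitting nor reweighting makes progress, we double the data, which gains one bit of accuracy.

The main lemma says that such a doubling raises the objective by only $O(r)$. Each halving lowers it by order $p/\log^2N$. Hence only $O(r\log^2N/p)$ lines can be halved often, and almost all others become accurate enough for exact rounding.

For Theorem 3 we repeat this procedure modulo the row or column space found so far. By (2), little rank remains to be found when few lines are wrong. Each round therefore halves a weighted count of the wrong lines.

## 4 Applications to coherent matrices

A matrix of rank $r$ is in *general position* if any $r$ rows, and any $r$ columns, are linearly independent. Lowering the rank by $d\le r$ then takes $n_1-r+d$ rows or $n_2-r+d$ columns. So the strength is $\min(n_1,n_2)/r$.

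**Corollary 6 (General position).** Every rational $n\times n$ matrix of rank $r$ in general position can be recovered in polynomial time, with high probability, from $O(nr\log^3n)$ uniformly random entries.

An example is $M_{ij}=(2^i+2^j)^{r-1}$ with $2\le r\le n$, which factors through Vandermonde matrices. Its column space contains $(2^i)_i$, so it has a leverage score of at least $3/4$. The bounds of [4, 5] then ask for all entries. The same vector is exponentially close to sparse vectors, so the regularity condition of [10] fails too.

Strength is unchanged when lines are multiplied by nonzero numbers. It is also at least $n/(\mu r)$, because a set of rows that supports a $d$-dimensional subspace of the column space has total leverage at least $d$, and likewise for columns. Thus $O(\mu rn\log^3n)$ entries suffice for any unknown diagonal rescaling of a $\mu$-incoherent matrix. This is the situation that motivates [9].

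## 5 Proofs

We first prove an extension of Theorem 5 that allows a known subspace and some arbitrary columns. We then iterate it to obtain Theorem 3. In Sections 5.1–5.4, $N$ may be any upper bound on $n_1+n_2$.

**Theorem 7 (Completion modulo a subspace).** There is an absolute constant $C_1$, and for each integer $\lambda\ge1$ there are $c_\lambda>0$ and a deterministic polynomial-time algorithm, with the following property. Let $\nu$ be rational with $1/N\le\nu\le c_\lambda p/\log^2N$. Let $\mathcal B\subset\mathbb R^{n_2}$ be a fixed subspace with leverage scores at most $\nu/6$. The algorithm also receives $\nu$ and a rational basis of $\mathcal B$.

With probability at least $1-N^{-10}$, the following holds for all $\beta$ and all $\beta$-bit $M$. Suppose that, outside a set $H$ of columns, $M$ agrees with a matrix $M^0$ whose rows span at most $s$ dimensions modulo $\mathcal B$. Then the output equals $M$ outside a set $I$ of rows and a set $J$ of columns with
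$$\lambda|I|+|J|\le C_1\left(s/\nu+|H|+1/\lambda\right).$$

It is important that $C_1$ does not depend on $\lambda$. Theorem 5 is the case $\lambda=1$, $\mathcal B=\{0\}$, $H=\emptyset$ and $\nu\asymp p/\log^2N$. Its claim is trivial if this $\nu$ is below $1/N$.

### 5.1 Auxiliary statements

For a positive vector $y$, let $\Pi_y$ be the orthogonal projector onto $D_y\mathcal B$. Let $\Gamma(y)=\frac12\log\det(B^TD_y^2B)$, where the columns of $B$ are an orthonormal basis of $\mathcal B$. Since $\Pi_{yz}^\perp D_z\Pi_y=0$, every $A$ satisfies
$$AD_z\Pi_{yz}^\perp=A\Pi_y^\perp D_z\Pi_{yz}^\perp. \tag{3}$$

For $A=U\Sigma V^T$ we define
$$\Phi(A)=\operatorname{Tr}\log(\mathbb 1+\Sigma),\qquad \mathcal S(A)=U\Sigma(\mathbb 1+\Sigma)^{-1}V^T.$$
The even function $|\sigma|-\log(1+|\sigma|)$ is convex with a 1-Lipschitz derivative. Hence $\|\cdot\|_*-\Phi$ is convex, and its gradient $\mathcal S$ is 1-Lipschitz in Frobenius norm.

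**Lemma 8 (Rescaling one line).** Multiply a line of $A$ by $\gamma>0$. If it is column $j$, also multiply $y_j$ by $\gamma$. Then $\|A\Pi_y^\perp\|_*$, $\Phi(A\Pi_y^\perp)$ and $\Gamma(y)$ increase by at most $(\gamma^2-1)/2$ times, respectively:

- the marginal of the line in $A\Pi_y^\perp$;
- its marginal in $\mathcal S(A\Pi_y^\perp)$;
- $(\Pi_y)_{jj}$ for column $j$, and zero for a row.

*Proof.* Put $A'=A\Pi_y^\perp$. The first two quantities equal $\operatorname{Tr}\psi(A'^TA')$ for the concave functions $\psi(x)=\sqrt x$ and $\psi(x)=\log(1+\sqrt x)$. Rescaling a row $a^T$ of $A'$ adds $(\gamma^2-1)aa^T$ to $A'^TA'$. By concavity of trace functions on the row space of $A'$, the increase is at most $(\gamma^2-1)\,a^T\psi'(A'^TA')a$. This is the claimed bound.

For a column, (3) shows that the new matrix is the rescaled $A'$ times a projector. The projector does not increase singular values, so the transposed argument applies. Finally, $\Gamma$ changes by $\frac12\log\bigl(1+(\gamma^2-1)(\Pi_y)_{jj}\bigr)$, and $\log(1+x)\le x$. ∎

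**Lemma 9 (Reweighted subspaces).** Let $0<z\le1$ entrywise, $J=\{j:z_j<1\}$ and $\omega=\sum_{j\in J}(\Pi_y)_{jj}$. Then
$$\Gamma(yz)\ge\Gamma(y)+\sum_j(\Pi_y)_{jj}\log z_j,\qquad \sum_{j\in J}(\Pi_{yz})_{jj}\le\omega,\qquad \|\Pi_{yz}\Pi_y^\perp\|_F^2\le\omega .$$

*Proof.* Let $B$ now be an orthonormal basis of $D_y\mathcal B$. Its squared maximal minors form a probability distribution on sets of coordinates, under which $j$ is included with probability $(\Pi_y)_{jj}$. The Cauchy–Binet formula and Jensen's inequality give the first claim.

Since $B^TD_z^2B\preceq\mathbb 1$, the leverage scores outside $J$ do not decrease. The total is fixed, which gives the second claim.

The two projectors have equal rank, so
$$\|\Pi_{yz}\Pi_y^\perp\|_F^2=\|\Pi_{yz}^\perp\Pi_y\|_F^2=\|\Pi_{yz}^\perp(\mathbb 1-D_z)\Pi_y\|_F^2\le\omega. \qquad ∎$$

Let $\mathcal C(\theta,\tau)$ be the set of matrices $LR^T+A\Pi_y$ such that:

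- all rows of $L$, $R$, $A$ and $\Pi_y$ have squared norm at most $\theta$;
- $\|L\|_F^2$, $\|R\|_F^2$ and $\|A\|_F^2$ are at most $\tau$;
- at most $\tau/\theta$ entries of $y$ differ from 1.

The next lemma is our only probabilistic input. It is proved in the appendix.

**Lemma 10 (Uniform sampling bound).** For each $\eta\in(0,1)$ there is $c'_\eta\in(0,1/4]$ with the following property. Fix $\mathcal B$ and $1/N\le\theta\le c'_\eta p/\log^2N$. With probability at least $1-N^{-10}$,
$$\bigl|\|W\|_\Omega^2-\|W\|_F^2\bigr|\le\eta\left(\|W\|_F^2+\tau\right)\qquad\text{for all }\tau\ge1/N\text{ and }W\in\mathcal C(\theta,\tau).$$

### 5.2 The algorithm

A *state* consists of an integer $t$, integer exponents $a_i,b_j\ge0$ for the rows and columns, and a matrix $Y$. It determines
$$K_{ij}=2^{t-a_i-b_j}M_{ij},\qquad y_j=2^{-b_j},\qquad \Pi=\Pi_y,$$
$$\rho=\|K-Y\|_\Omega^2,\qquad \kappa=\|\mathcal S(Y\Pi^\perp)\|_*,$$
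and the potential
$$\Psi=\tfrac12\rho+\Phi(Y\Pi^\perp)+\Gamma(y)+\lambda\nu\sum_ia_i+\nu\sum_jb_j .$$
Lemma 9 and the leverage bound on $\mathcal B$ give
$$\Psi\ge\tfrac12\rho+\lambda\nu\sum_ia_i+\tfrac\nu2\sum_jb_j\geq 0. \tag{4}$$

The *load* of a line is its contribution to $\rho$, plus its marginal in $\mathcal S(Y\Pi^\perp)$, plus $\Pi_{jj}$ if it is column $j$. Its *price* is $\lambda\nu$ for a row and $\nu$ for a column. Put $\zeta=\sqrt{\nu/\lambda}$.

We start with $Y=0$, all exponents zero, and $t=t_0=-\beta-O(\log(\lambda N))$, chosen so that $\rho\le\zeta^2$. Let $t_*=2(2\beta+3-t_0)$. Each iteration computes
$$\tilde Y=Y+P_\Omega(K-Y)+p\,\mathcal S(Y\Pi^\perp),\qquad Y^+=\tilde Y\Pi+\operatorname{soft}_p(\tilde Y\Pi^\perp),$$
where $\operatorname{soft}_p$ replaces each singular value $\sigma$ by $\max(\sigma-p,0)$. It sets $\Delta=\|Y^+-Y\|_F$, replaces $Y$ by $Y^+$, and then applies the first rule that fits.

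1. If $\Delta>p\zeta/2$, do nothing more.
2. If a line has load above 4 times its price, raise its exponent by one and halve that line of $Y$.
3. If a line with positive exponent has load below $1/3$ of its price, lower its exponent by one and double that line of $Y$.
4. Otherwise call the state *balanced*. Stop if $t=t_0+t_*$. If not, raise $t$ by one and double $Y$.

The output is the matrix $(2^{a_i+b_j-t}Y_{ij})$, with each entry rounded to a nearest $\beta$-bit rational by continued fractions.

**Progress.** Linearize the concave function $\Phi-\|\cdot\|_*$ and bound the Hessian of $\rho/2$ by $1/p$. This gives a $1/p$-strongly convex majorant of $\Psi$ that is tight at $Y$ and is minimized by $Y^+$. So the update lowers $\Psi$ by at least $\Delta^2/(2p)$.

By Lemma 8, rule 2 changes $\Psi$ by at most $\text{price}-\frac38\,\text{load}$, and rule 3 by at most $\frac32\,\text{load}-\text{price}$. Thus an iteration that ends in one of rules 1–3 lowers $\Psi$ by at least $p\zeta^2/32$. This remains true if the thresholds $p\zeta/2$, $4$ and $1/3$ are relaxed to $p\zeta/4$, $3$ and $1/2$.

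Rule 4 raises $\Psi$ by at most $\frac32\rho+\kappa$, because $\log\frac{1+2\sigma}{1+\sigma}\le\frac{\sigma}{1+\sigma}$.

**Stationarity.** Write $Y^+\Pi^\perp=U\Sigma V^T$ and $\Xi=\Sigma(\mathbb 1+\Sigma)^{-1}$. The matrix $(\tilde Y-Y^+)/p$ is a subgradient of the nuclear norm at $Y^+\Pi^\perp$. Let $G$ be this matrix minus $\mathcal S(Y^+\Pi^\perp)$. Then
$$G-\tfrac1pP_\Omega(K-Y^+)=\tfrac1p(\mathbb 1-P_\Omega)(Y-Y^+)+\mathcal S(Y\Pi^\perp)-\mathcal S(Y^+\Pi^\perp),$$
which has Frobenius norm at most $2\Delta/p$. So in a balanced state, where $Y$ denotes the updated matrix,
$$\|G\|\le1,\qquad G\Pi=0,\qquad U^TGV=\mathbb 1-\Xi,\qquad \bigl\|G-\tfrac1pP_\Omega(K-Y)\bigr\|_F\le\zeta. \tag{5}$$

### 5.3 Balanced states

Let $\epsilon\le1/200$ be an absolute constant, fixed at the end of the next proof. Put
$$\theta=\lambda\nu/\epsilon,\qquad \eta=\epsilon^2/\lambda,\qquad h_0=s+\nu|H|+\zeta^2 .$$
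Choose $c_\lambda$ so that Lemma 10 applies with $\eta$ and $2\theta$. In particular $\theta\le1$. From now on we assume that its event holds.

**Lemma 11 (Balanced states are accurate).** In every balanced state, $\rho+\kappa=O(h_0)$. Moreover, $|K_{ij}-Y_{ij}|\le1$ outside rows $I$ and columns $J$ with $\lambda|I|+|J|=O(h_0/\nu)$. The implied constants are absolute.

*Proof.* Put $E=K-Y$, $h=h_0+\rho+\kappa$ and $h_1=h_0+\epsilon h\le2h$. Let $K^0$ be $M^0$ weighted in the same way as $K$. Until $\epsilon$ is fixed, no implied constant depends on $\epsilon$ or $\lambda$.

*Step 1: flattening the error.* Choose $\delta_0\in(0,1)$ with $\delta_0\|K-K^0\|_*\le\zeta^2$. Consider weights $0<x_i,z_j\le1$ with $z_j\le\delta_0$ on $H$, and put
$$W=D_xED_z,\qquad \Pi'=\Pi_{yz},\qquad W'=W\Pi'^\perp .$$
Choose the weights to minimize
$$\|W'\|_*+\tfrac12\|W\|_F^2+\Gamma(yz)-\theta\sum_i\log x_i-\theta\sum_j\log z_j .$$
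We have $\Pi_{jj}\le4\nu\le\theta/2$. By Lemma 9, the objective therefore tends to infinity when any weight tends to zero. So a minimizer exists.

For a given line, let $\ell$ be its marginal in $W'$, plus its squared norm in $W$, plus $\Pi'_{jj}$ if it is column $j$. Minimality and Lemma 8 give
$$\tfrac12(\gamma^2-1)\ell-\theta\log\gamma\ge0$$
for every feasible rescaling $\gamma$ of its weight. Letting $\gamma\uparrow1$ shows $\ell\le\theta$. If the weight is below its upper limit, letting $\gamma\downarrow1$ shows $\ell=\theta$.

Let $I=\{i:x_i<1\}$, $J=\{j:z_j<1\}\supset H$ and $w=\|W'\|_*+\|W\|_F^2$. Lemma 9 gives $\sum_{j\in J}\Pi'_{jj}\le4\nu|J|$. Summing the equalities $\ell=\theta$ thus yields
$$|I|\le w/\theta,\qquad |J\setminus H|\le(2w+8h)/\theta. \tag{6}$$

Suppose $u$ columns have a positive exponent $b_j$. Each has load at least $\nu/3$, and by Lemma 9 their total leverage in $\Pi$ is at most $u\nu/6$. Hence $u\le6(\rho+\kappa)/\nu$. Together with (6), this shows that at most $\tau/\theta$ entries of $yz$ differ from 1, where
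$$\tau=2w+7h\theta/\nu\ge1/N .$$
Applying (1) to $W'$, we conclude that $W=W'+W\Pi'\in\mathcal C(\theta,\tau)\subset\mathcal C(2\theta,2\tau)$. Note that $\eta\tau\le\epsilon(2w+7h)$.

*Step 2: the flattened error is small.* At most $2\kappa$ singular values of $Y\Pi^\perp$ are at least 1, and the others sum to at most $2\kappa$. Put
$$W''=D_x(K^0-Y)D_z\Pi'^\perp .$$
Then $\|W'-W''\|_*\le\zeta^2$. By (3), the matrix $D_xK^0D_z\Pi'^\perp$ has rank at most $s$, and $Y$ may be replaced by $Y\Pi^\perp$ in $W''$. So $W'$ is within nuclear distance $2\kappa+\zeta^2$ of a matrix of rank at most $s+2\kappa$. Mirsky's theorem gives
$$\|W'\|_*\le\sqrt{s+2\kappa}\,\|W\|_F+2\kappa+\zeta^2. \tag{7}$$

It follows that $w\le\frac32\|W\|_F^2+3h$. Since $\|W\|_\Omega^2\le\rho$, Lemma 10 gives $\|W\|_F^2\le h+\epsilon(5w+14h)$. Together these imply $w\le5h$.

By (6) and rule 2, the lines in $I$ and $J$ have total load $O(\lambda\nu h/\theta+\nu|H|)=O(h_1)$. Consequently, using Lemma 9 for the last bound,
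$$\|E-W\|_\Omega^2=O(h_1),\qquad \langle E,E-W\rangle_\Omega=O(h_1),\qquad \|\Pi'\Pi^\perp\|_F^2=O(h_1). \tag{8}$$

*Step 3: bounding $\kappa$.* Let $L=U\Xi^{1/2}$ and $R=V\Xi^{1/2}$. These are contractions with squared Frobenius norm $\kappa$ and squared row norms at most $\theta$. They satisfy $R=\Pi^\perp R$ and $Y\Pi^\perp=L(\mathbb 1-\Xi)^{-1}R^T$.

Let $Q=LPR^T$ with $\|P\|\le1$. Then $\|Q\|\le1$ and $\|Q\|_F^2\le\kappa$. The matrices $Q$ and $W\pm Q$ lie in $\mathcal C(2\theta,2\tau)$, so in particular $\|Q\|_\Omega^2=O(h)$. Consider the numbers
$$\langle G,Q\rangle,\quad\langle E,Q\rangle_\Omega,\quad\langle W,Q\rangle_\Omega,\quad\langle W,Q\rangle,\quad\langle W',Q\rangle,\quad\langle W'',Q\rangle .$$
The five successive differences are at most:

- $\zeta\sqrt\kappa$, by (5);
- $\|E-W\|_\Omega\|Q\|_\Omega$;
- $O(\epsilon h)$, by Lemma 10 for $W\pm Q$ and polarization;
- $\|W\|_F\|\Pi'\Pi^\perp\|_F$, since $Q=Q\Pi^\perp$;
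- $\zeta^2$.

By (8), each is $O(\sqrt{h_1h})$. Maximizing over $P$ and using (5), we get
$$\|L^TW''R-\Xi(\mathbb 1-\Xi)\|_*=O(\sqrt{h_1h}). \tag{9}$$

The singular values of $Y$ may be huge. To avoid any dependence on them, we compare the block matrices
$$F=\begin{pmatrix}L^TW''R&L^TD_xL\\ R^TD_z\Pi'^\perp R&\Xi-\mathbb 1\end{pmatrix},\qquad F_0=\begin{pmatrix}\Xi(\mathbb 1-\Xi)&\Xi\\ \Xi&\Xi-\mathbb 1\end{pmatrix}.$$
The matrices $L^T(\mathbb 1-D_x)L$ and $R^T(\mathbb 1-D_z)R$ are positive semidefinite. Their traces are at most the total load of $I$ and $J$, which is $O(h_1)$. Also $\|R^TD_z\Pi'R\|_*\le\sqrt\kappa\,\|\Pi'\Pi^\perp\|_F$. With (8) and (9), this gives
$$\|F-F_0\|_*=O(\sqrt{h_1h}).$$

Let $d$ be the size of $\Xi$. By (3), the Schur complement of the lower right block of $F$ is
$$L^TW''R+L^TD_xY\Pi^\perp D_z\Pi'^\perp R=L^TD_xK^0D_z\Pi'^\perp R .$$
Hence $\operatorname{rank}F\le d+s$.

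On the other hand, $F_0$ splits into symmetric $2\times2$ blocks, one for each diagonal entry $\xi\in(0,1)$ of $\Xi$. Such a block has norm between $1/2$ and $1$, and its determinant has modulus $\xi(1-\xi+\xi^2)\ge\xi/2$. Its singular values are therefore at least $1/2$ and $\xi/2$. So all but the $d+s$ largest singular values of $F_0$ sum to at least $(\kappa-s)/2$. By Mirsky's theorem and $s\le h_1$,
$$s+\kappa=O(\sqrt{h_1h}). \tag{10}$$

*Step 4: bounding $\rho$.* By (8) and (5),
$$\rho\le\langle E,W\rangle_\Omega+O(h_1)\le\langle G,W\rangle+O(\sqrt{h_1h}),$$
$$\langle G,W\rangle\le\|W\Pi^\perp\|_*\le\|W'\|_*+\|W\|_F\|\Pi'\Pi^\perp\|_F .$$
Inserting (7), (8) and (10) gives $\rho=O(h_1^{1/4}h^{3/4})$. The same bound holds for $h_0$ and $\kappa$, and hence for $h$. Thus $h\le C_2(h_0+\epsilon h)$ for an absolute constant $C_2$.

We fix $\epsilon\le1/(2C_2)$ and obtain $h\le2C_2h_0$. Now (6) gives $\lambda|I|+|J|=O(h_0/\nu)$. Outside $I$ and $J$ we have $E_{ij}^2=W_{ij}^2\le\theta\le1$. ∎

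### 5.4 Proof of Theorem 7

*Correctness.* Rule 4 raises $t$ exactly $t_*$ times. By Lemma 11, the final potential is $O(t_*h_0)$. By (4),
$$\lambda\,\#\{i:a_i>t_*/4\}+\#\{j:b_j>t_*/4\}=O(h_0/\nu).$$
Discard these lines, together with those given by Lemma 11 for the final state. At every remaining position,
$$|M_{ij}-2^{a_i+b_j-t}Y_{ij}|\le2^{-t_0-t_*/2}=2^{-2\beta-3}.$$
Distinct $\beta$-bit rationals differ by at least $2^{-2\beta}$. So rounding returns $M_{ij}$, even if $Y_{ij}$ is known only up to $\pm1$. Since $h_0/\nu=s/\nu+|H|+1/\lambda$, this is the claim.

*Running time.* In any balanced state, $\rho+\kappa$ is the total load of the rows and is at most $4\lambda\nu N$. So for every $\Omega$, the total increase of $\Psi$ is polynomially bounded. All other iterations lower $\Psi\ge0$ by at least $p\zeta^2/32$, so there are polynomially many.

*Finite precision.* For a rational state, $Y^+$, $\Delta$ and the new loads can be approximated to any prescribed number of bits in polynomial time. They involve only rational operations and Lipschitz functions of singular values. We decide the tests using the slack in the thresholds noted in Section 5.2. Then every application of rules 1–3 makes the stated progress, and a state that is declared balanced is balanced for the exact $Y^+$.

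At the end of each iteration we round $Y$ to a dyadic grid. By (4), $\rho$ is polynomially bounded, and $\Phi$ is $\sqrt N$-Lipschitz. An inverse polynomial mesh therefore changes $\Psi$ by at most $p\zeta^2/64$, which preserves the bounds above. An iteration moves $Y$ by a polynomially bounded amount and then at most doubles it, so all bit lengths stay polynomial. ∎

### 5.5 Proof of Theorem 3

We need an elementary form of Forster's rescaling [12].

**Lemma 12 (Preconditioning).** Let $B$ be an integer matrix of full column rank. Suppose that, for every $u$, deleting any $u$ rows lowers its rank by at most $\alpha u$. In time polynomial in the size of $B$ and in $1/\alpha$, one can find $y_j=2^{-b_j}$ such that the range of $D_yB$ has leverage scores at most $2\alpha$.

*Proof.* Start with all $y_j=1$, and halve $y_j$ whenever its leverage score exceeds $2\alpha$. By Lemma 8, each step lowers $\frac12\log\det(B^TD_y^2B)$ by at least $3\alpha/4$.

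After $m$ steps, choose a basis among the rows greedily, in order of increasing $b_j$. For each $i\ge1$, it has at most $\alpha\,\#\{j:b_j\ge i\}$ members with $b_j\ge i$. So its exponents sum to at most $\alpha m$. The Cauchy–Binet formula gives $\frac12\log\det(B^TD_y^2B)\ge-\alpha m\log2$. As $\log2<3/4$, we get $m=O(\alpha^{-1}\log\det B^TB)$. ∎

*Proof of Theorem 3.* Let $r=\operatorname{rank}M$ and $\chi=\operatorname{str}(M)$. Fix an integer $\lambda\ge6+6C_1$, and let $q=\lfloor\log_2N\rfloor+1$. Since $1-(1-p/q)^q\le p$, we can generate $q$ independent samples of rate $p/q$ inside $\Omega$.

Choose a rational $\nu$ between $\frac12$ and $1$ times $c_\lambda p/(q\log^2N)$, and put $k=12\lambda/\nu$. For large enough $C$, the hypothesis gives $\chi\ge2k$. In particular $\nu\ge1/N$.

Say that $X$ has *cost at most $m$* if it equals $M$ outside rows $I$ and columns $J$ with $|I|+\lambda|J|\le m$. We describe one round, which uses one of the $q$ samples. It takes a $\beta$-bit matrix $X$ of cost at most $m$, where $m\ge1$. It returns a matrix whose transpose has cost at most $m/2$ with respect to $M^T$. The sets $I$ and $J$ are used only in the analysis.

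*Finding a subspace.* Compute sets $S,T$ that minimize
$$k\operatorname{rank}X_{S,T}+|S^c|+\lambda|T^c| . \tag{11}$$
The number $\operatorname{rank}X_{S,T}+|T^c|$ is the rank of the rows of $X$ in $S$ together with the unit vectors $e_j$, $j\in T^c$. So (11) is a submodular function of $S\sqcup T^c$. Such functions can be minimized in polynomial time from their values [21].

Let $d=|S^c|+\lambda|T^c|$. Comparison with the pair $(I^c,J^c)$ gives
$$k\operatorname{rank}X_{S,T}+d\le kr+m .$$
On the other hand, (2) gives
$$\operatorname{rank}X_{S,T}\ge\operatorname{rank}M_{S\setminus I,\,T\setminus J}\ge r-(d+m)/\chi .$$
Since $k/\chi\le1/2$, these inequalities imply $d\le3m$.

Let $\mathcal B\subset\mathbb R^T$ be the row space of $X_{S,T}$. By minimality in (11), deleting $u$ further columns lowers its dimension by at most $\lambda u/k=\nu u/12$. Lemma 12 yields weights $y$ for which $D_y\mathcal B$ has leverage scores at most $\nu/6$.

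*Completing modulo this subspace.* At most $4m$ rows lie outside $S\setminus I$. By (2), we can write $M=AM_{S\setminus I,\,\cdot}+M'$ with $\operatorname{rank}M'\le4m/\chi$. Put
$$M^0=AX_{S\setminus I,\,T}+M'_{\cdot,T}.$$
This matrix agrees with $M_{\cdot,T}$ outside the columns $H=J\cap T$, and $|H|\le m/\lambda$. Modulo $\mathcal B$, its rows span $s\le4m/\chi\le\nu m/\lambda$ dimensions.

Apply Theorem 7 to $M_{\cdot,T}D_y$ and $D_y\mathcal B$, with the bit bound increased to account for $y$. The sample of this round is independent of $T$, $y$ and $\mathcal B$. Undo the weights, and put zeros in the columns $T^c$ and in place of any entry that is not $\beta$-bit. With probability at least $1-N^{-10}$, the result equals $M$ outside rows $I'$ and columns $J'$ with
$$\lambda|I'|+|J'|\le|T^c|+C_1\left(s/\nu+|H|+1/\lambda\right)\le(3+3C_1)\frac m\lambda\le\frac m2 .$$
This is the required bound for the transposes.

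*Iteration.* The matrix $X=0$ has cost at most $N$, and $M^T$ has the same strength as $M$. Run $q$ rounds, transposing after each. With probability at least $1-qN^{-10}\ge1-N^{-9}$, the final cost is at most $N/2^q<1$. Then no entry is wrong. ∎

## 6 Discussion and outlook

**Logarithms.** One factor $\log N$ in Theorem 3 is necessary in general, since every line must be observed. We do not know whether the other two can be removed. For incoherent matrices, the bounds of [4, 5] are better by this factor $\log^2N$.

**Noise.** Our theorems concern exact data. No uniform stability bound can depend on the strength alone, because $e_1e_1^T$ is a limit of rank-one matrices in general position. It would be interesting to find an efficient estimator that is nearly optimal for each matrix at each noise level.

**Running time.** We have not tried to reduce the degree of the polynomial. The algorithms of [10] are much faster, and tolerate noise, on the matrices to which they apply.

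## Appendix: Proof of the uniform sampling bound

We prove Lemma 10. Implied constants may depend on $\eta$. The hypothesis gives $\theta\le1$ and $p\ge1/N$. The class $\mathcal C(\theta,\tau)$ grows with $\tau$ and is constant for $\tau\ge N$. After halving $\eta$, it suffices to treat the $O(\log N)$ powers of two $\tau\in[1/N,2N]$.

### A.1 An entrywise net

Let $\delta^2\le\theta\min(\theta,\tau)$ and $\log(1/\delta)=O(\log N)$. Put $k=\theta\tau/\delta^2$, so that $k\ge\max(1,\tau/\theta)$. We claim that $N^{O(k)}$ matrices approximate all of $\mathcal C(\theta,\tau)$ entrywise to within $\delta$. We encode $LR^T+A\Pi_y$ in three parts, each with error at most $\delta/3$.

*The projector.* There are $N^{O(k)}$ choices for the set of $u\le k$ coordinates where $y_j\neq1$. Fix one. The entries of $\Pi_y$ are rational functions of these $u$ variables, with degree at most $2N$ and positive denominator.

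We use Warren's bound [22], in the form that allows zeros [23]: any $m\ge u\ge1$ real polynomials of degree at most $d$ in $u$ variables have at most $(O(dm/u))^u$ sign patterns. Compare all entries of $\Pi_y$ with all multiples of $\delta/(3N)$ in $[-1,1]$. This sorts the admissible projectors into $N^{O(k)}$ classes. Fix one member $\hat\Pi$ of each class. Replacing $\Pi_y$ by its representative changes each entry of $A\Pi_y$ by at most $\delta/3$.

*The matrix $A$.* Here we use the perceptron argument. Let $a_i$ and $\pi_j$ be the rows of $A$ and $\hat\Pi$, and start from $\hat a_i=0$. While some $|\langle a_i-\hat a_i,\pi_j\rangle|$ exceeds $\delta/3$, add $\pm\delta\pi_j/(3\theta)$ to $\hat a_i$, with the sign of that inner product.

Each step lowers $\sum_i\|a_i-\hat a_i\|^2$ by at least $\delta^2/(9\theta)$. So there are at most $9k$ steps. Each is described by $(i,j,\pm)$, which gives $N^{O(k)}$ possible outcomes.

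*The matrix $LR^T$.* Here we use random hyperplane sketches [24], with a length adapted to each vector. Replace each row $v$ of $L$ or $R$ with $\theta\|v\|^2\le\delta^2/9$ by zero. This affects only entries of modulus at most $\delta/3$, and at most $18k$ rows remain.

Let $g_1,g_2,\dots$ be independent standard Gaussian vectors. For each remaining row $v$, record its index, its norm up to $\delta/24$, and the signs of $\langle g_i,v\rangle$ for
$$i\le k_v=\lceil C_3\theta\|v\|^2\delta^{-2}\log N\rceil .$$
The whole record has $O(k\log N)$ bits.

Two rows $v,v'$ receive different signs with probability equal to their angle divided by $\pi$. They share at least $C_3\|v\|^2\|v'\|^2\delta^{-2}\log N$ trials. For a large absolute constant $C_3$, Hoeffding's inequality shows that, for some choice of the $g_i$, all empirical angles are accurate to within $\delta/(6\|v\|\|v'\|)$. The record alone then determines these inner products to within $\delta/3$. This proves the claim.

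### A.2 Concentration on level sets

Put $\gamma=\eta/20$, $t_-=\sqrt{\gamma\tau p}/N$ and $t_+=2\sqrt{\theta\min(\theta,\tau)}$. All entries of a matrix $W\in\mathcal C(\theta,\tau)$ have modulus at most $t_+$. Let $n(t)$ count the entries of modulus above $t$, and let $n_\Omega(t)$ be $1/p$ times the number of these in $\Omega$. Then
$$\|W\|_F^2=\int_0^{t_+}2t\,n(t)\,dt,\qquad \|W\|_\Omega^2=\int_0^{t_+}2t\,n_\Omega(t)\,dt .$$
The range $t\le t_-$ contributes at most $\gamma\tau$ to either integral.

For each power $t$ of $1+\gamma$ in $[t_-/2,t_+]$, take the net from A.1 with $\delta=\gamma t$. Each net element $\hat W$ defines a set $F=\{(i,j):|\hat W_{ij}|>t\}$. By Bernstein's inequality,
$$\Bigl|\tfrac1p|F\cap\Omega|-|F|\Bigr|\le\gamma|F|+\frac{3v}{\gamma p}$$
except with probability $2e^{-v}$. Take $v$ to be a large multiple of $\theta\tau\delta^{-2}\log N$. By a union bound, this holds for all $\tau$, $t$ and $F$ with probability at least $1-N^{-10}$.

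If $\hat W$ approximates $W$, then $F$ lies between the level sets of $|W|$ at $(1+\gamma)t$ and at $(1-\gamma)t$. By monotonicity, every $t\in[t_-,t_+]$ therefore satisfies
$$n_\Omega(t)\le(1+2\gamma)\,n\bigl((1-3\gamma)t\bigr)+O\Bigl(\frac{\theta\tau\log N}{pt^2}\Bigr),$$
and the same holds with $n$ and $n_\Omega$ exchanged. Since $\log(t_+/t_-)\le O(\log N)$, integration gives
$$\|W\|_\Omega^2\le\frac{1+2\gamma}{(1-3\gamma)^2}\|W\|_F^2+\gamma\tau+O\Bigl(\frac{\theta\tau\log^2N}{p}\Bigr),$$
and the same with the two norms exchanged. The leading factor is at most $1+\eta$. For small enough $c'_\eta$, the other terms sum to at most $\eta\tau$. ∎

## References

1. E. J. Candès and B. Recht, Exact matrix completion via convex optimization, *Found. Comput. Math.* 9 (2009).
2. E. J. Candès and T. Tao, The power of convex relaxation: near-optimal matrix completion, *IEEE Trans. Inf. Theory* 56 (2010).
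3. D. Gross, Recovering low-rank matrices from few coefficients in any basis, *IEEE Trans. Inf. Theory* 57 (2011).
4. E. Hariri, Optimal matrix completion, arXiv:2611.40571.
5. H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu and B. Zhou, Achieving order-optimal matrix completion via nuclear norm minimization, arXiv:2612.05894.
6. F. J. Király, L. Theran and R. Tomioka, The algebraic combinatorial approach for low-rank matrix completion, arXiv:1211.4116.
7. D. L. Pimentel-Alarcón, N. Boston and R. D. Nowak, A characterization of deterministic sampling patterns for low-rank matrix completion, arXiv:1503.02596.
8. Y. Chen, S. Bhojanapalli, S. Sanghavi and R. Ward, Completing any low-rank matrix, provably, *J. Mach. Learn. Res.* 16 (2015).
9. S. Wang, T. Zhang and Z. Zhang, Adjusting leverage scores by row weighting: a practical approach to coherent matrix completion, arXiv:1412.7938.
10. J. A. Kelner, J. Li, A. Liu, A. Sidford and K. Tian, Matrix completion in almost-verification time, arXiv:2308.03661.
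11. M. Kliesch, R. Kueng, J. Eisert and D. Gross, Improving compressed sensing with the diamond norm, arXiv:1511.01513.
12. J. Forster, A linear lower bound on the unbounded error probabilistic communication complexity, *J. Comput. Syst. Sci.* 65 (2002).
13. I. Diakonikolas, D. M. Kane and C. Tzamos, Forster decomposition and learning halfspaces with noise, NeurIPS 2021.
14. M. B. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford, Uniform sampling for matrix approximation, ITCS 2015.
15. M. Fazel, H. Hindi and S. Boyd, Log-det heuristic for matrix rank minimization with applications to Hankel and Euclidean distance matrices, American Control Conference 2003.
16. R. Mazumder, T. Hastie and R. Tibshirani, Spectral regularization algorithms for learning large incomplete matrices, *J. Mach. Learn. Res.* 11 (2010).
17. N. Srebro, K. Sridharan and A. Tewari, Smoothness, low noise and fast rates, NIPS 2010.
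18. E. Hazan, S. Kale and S. Shalev-Shwartz, Near-optimal algorithms for online matrix prediction, COLT 2012.
19. T. Lee, A. Shraibman and R. Špalek, A direct product theorem for discrepancy, CCC 2008.
20. D. R. Karger, Random sampling and greedy sparsification for matroid optimization problems, *Math. Program.* 82 (1998).
21. M. Grötschel, L. Lovász and A. Schrijver, The ellipsoid method and its consequences in combinatorial optimization, *Combinatorica* 1 (1981).
22. H. E. Warren, Lower bounds for approximation by nonlinear manifolds, *Trans. Amer. Math. Soc.* 133 (1968).
23. R. Pollack and M.-F. Roy, On the number of cells defined by a set of polynomials, *C. R. Acad. Sci. Paris* 316 (1993).
24. M. Charikar, Similarity estimation techniques from rounding algorithms, STOC 2002.
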